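\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\Nm}{\mathrm{N}}
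\newcommand{\disc}{\operatorname{disc}}
\newcommand{\ran}{r_{\mathrm{an}}}

\begin{document}
\title{Ranks of elliptic curves in quantum polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a quantum algorithm that decides unconditionally, in polynomial time, whether an elliptic curve over $\Q$ has analytic rank zero, one, or more. In particular, Tunnell's criterion for congruent numbers can be tested in quantum polynomial time. If the curve satisfies the Birch and Swinnerton-Dyer conjecture, the algorithm returns its Mordell--Weil rank. Under the extended Riemann hypothesis, the output has a short classical certificate.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}
Let $E/\Q$ be an elliptic curve, given by an equation
\[
y^2=x^3+Ax+B,\qquad A,B\in\Z,\qquad \Delta:=-16(4A^3+27B^2)\neq0.
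\]
We measure the input by $h:=\lceil\log_2\max(|A|,|B|,4)\rceil$. The conductor $N$ divides $\Delta$, so $\log N=O(h)$. Write $r$ for the rank of $E(\Q)$. By modularity \cite{BCDT}, the function $L(E,s)$ is entire, and the \emph{analytic rank} $\ran$ is its order of vanishing at $s=1$. Put
\[
\Theta(E):=\frac{L^{(\ran)}(E,1)}{\ran!\cdot\Omega\cdot\Reg},
\]
where $\Omega$ is the real period and $\Reg$ the regulator. The Birch and Swinnerton-Dyer conjecture (BSD) says that $r=\ran$, that the Tate--Shafarevich group $\Sha$ is finite, and that
\begin{equation}\label{eq:bsd}
\Theta(E)=\frac{\#\Sha\cdot\prod_pc_p}{(\#E(\Q)_{\mathrm{tors}})^2},
\end{equation}
with $c_p$ the Tamagawa numbers. We prove the following.

\begin{theorem}\label{thm:intro}
There is a bounded-error quantum algorithm, running in time polynomial in $h$, that computes an integer $\rho(E)\geq r$ satisfying
\[
\min(\rho(E),2)=\min(\ran,2).
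\]
If BSD holds for $E$, then $\rho(E)=r$.
\end{theorem}

\begin{remark}
A fuller statement is Theorem~\ref{thm:main}. The running time and the displayed equality depend on no conjecture, not even a Riemann hypothesis. An output of $0$ or $1$ is provably the rank. BSD is needed only to know that an output of $2$ or more is not an overestimate; without some conjecture, no algorithm at all is known to compute $r$.
\end{remark}

\subsection{Motivation}
The standard conjectures make the rank computable \cite{Man}, but the resulting procedures take time exponential in $h$. This leaves a basic problem.

\begin{question}
Granting the standard conjectures, can the rank of $E$ be found in time polynomial in $h$? Can one at least decide in that time whether $L(E,1)=0$?
\end{question}

Theorem~\ref{thm:intro} answers both parts for quantum computers. The oldest instance is the congruent number problem. A squarefree integer $n\geq1$ is the area of a right triangle with rational sides exactly when $E_n:y^2=x^3-n^2x$ has positive rank. Put $a=1$ for $n$ odd and $a=2$ for $n$ even. Tunnell \cite{Tun} proved that $L(E_n,1)=0$ if and only if
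\begin{equation}\label{eq:tunnell}
\#\{2ax^2+y^2+8z^2=n/a\}=2\cdot\#\{2ax^2+y^2+32z^2=n/a\},
\end{equation}
where integer solutions are counted. The two sides are typically of size about $\sqrt n$. We compare them without computing either.

\subsection{Applications to complexity}
By ERH we mean the Riemann hypothesis for all Dedekind zeta functions.

\begin{corollary}\label{cor:intro}
Deciding whether $L(E,1)=0$, and in particular whether \eqref{eq:tunnell} holds, is in $\mathsf{BQP}$. Under ERH it is also in $\mathsf{NP}\cap\mathsf{coNP}$. If Tate--Shafarevich groups of elliptic curves over $\Q$ are finite, both statements also hold for deciding whether $E(\Q)$ is infinite, and hence for the congruent number problem.
\end{corollary}

Membership in $\mathsf{NP}$ is not evident here. The natural witness is a point of infinite order, and \eqref{eq:bsd} suggests that the smallest one often has exponentially many digits. Our certificates contain no rational points of $E$. A proof of ERH has recently been announced \cite{OAIa}; we keep it as a hypothesis.

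\subsection{Prior work \& special cases}
The classical way to test whether $L(E,1)=0$ is to sum a series of about $\sqrt N$ terms, or to use modular symbols \cite{Cre}. For the curves $E_n$ one can count the solutions in \eqref{eq:tunnell}. To our knowledge, every previous method that works for all $E$, classical or quantum, has a worst-case cost exponential in $h$, even under BSD and ERH. The same is true for the curves $E_n$ alone.

Descent bounds the rank from above. Djabri, Schaefer and Smart \cite{DSS} and Schaefer and Stoll \cite{SS} reduce the computation of the $\ell$-Selmer group to class groups and $S$-units of a number field, and \'Etienne \cite{Eti} does so for general finite Galois modules. These are the works closest to Sections~\ref{sec:prelim} and~\ref{sec:sub}.

On the quantum side, Hallgren \cite{Hal} computed units and class groups in fixed degree. Eisentr\"ager, Hallgren, Kitaev and Song \cite{EHKS} handled units in arbitrary degree, and Biasse and Song \cite{BS} extended this to $S$-units. Over finite fields, Kedlaya \cite{Ked} obtained zeta functions of curves from quantum class group computations. Thiel \cite{Thi} gave short certificates for class numbers under the Riemann hypothesis.

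\subsection{Obstructions in the prior techniques}
Analytic methods must distinguish zero from a number that may be exponentially small in $h$. Sampling the series, even with amplitude estimation, is too coarse for this.

A descent at a fixed prime $\ell$ gives the exact rank only when $\Sha[\ell]=0$. One can pass to $\ell^k$, but the bounds predicted for $\Sha$ allow the required $k$ to grow with $h$, and then the division fields have exponential degree. Finally, the general quantum class group algorithm relies on ERH to find generators, and a Selmer group computed from too few generators can be too small.

\subsection{Proof ideas}
We vary the prime, as in the point-counting algorithms of Schoof \cite{Sch} and Couveignes--Edixhoven \cite{CE}. If $\#\Sha\leq2^{O(h^2)}$, then only $O(h^2)$ primes divide $\#\Sha$. Among a slightly larger number of descents, one is therefore exact, and the least Selmer rank is $r$. All the primes can be taken polynomial in $h$, so the fields $F=\Q(E[\ell])$ have polynomial degree.

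For suitable $\ell$, the Selmer group is a space of equivariant homomorphisms from $E[\ell]$ into $F^\times/F^{\times\ell}$, cut out by valuations and one condition at $\ell$. The cohomological isomorphism behind this is classical \cite[\S9]{Gro}; its function field counterpart is used to compute \'etale cohomology in time polynomial in $\ell$ in \cite[\S4]{SV}. We find the relevant part of $F^\times/F^{\times\ell}$ with the algorithm of Biasse and Song. Random primes of exponential size replace the small primes that ERH would provide. This works because $F$ has no quadratic subfield of large discriminant, which keeps any Siegel zero away from $1$.

To remove BSD in analytic rank at most one, we use its known $\ell$-parts and the converse theorems of Iwasawa theory. This requires two estimates that are uniform in $E$: the rational number $\Theta(E)$ has $O(h)$ digits, and there are enough ordinary primes of size polynomial in $h$.

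\subsection{Leitfaden}
Section~\ref{sec:prelim} describes the Selmer group inside the division field, and Section~\ref{sec:sub} turns this description into an algorithm. Section~\ref{sec:exc} counts the primes at which descent can fail to be exact. Section~\ref{sec:main} proves the main theorem, using the running times established in Section~\ref{sec:comp}. The appendices treat supersingular primes, archimedean bounds and the Manin constant.

\section{Cohomological preliminaries}\label{sec:prelim}
Throughout, implied constants are absolute. For a prime $\ell$ and an abelian group $X$, we write $X/\ell$ for $X\otimes\F_\ell$. We put
\[
V:=E[\ell],\qquad F:=\Q(V),\qquad G:=\mathrm{Gal}(F/\Q),\qquad n:=[F:\Q]\leq\ell^4,
\]
and $s_\ell:=\dim\Sel_\ell(E/\Q)$. The field $F$ contains $\mu_\ell$.

\subsection{Admissible primes}
Masser and W\"ustholz \cite{MW} proved that if $E$ has no complex multiplication (CM), then $G=\mathrm{GL}(V)$ once $\ell$ exceeds an absolute constant times an absolute power of the height of $j(E)$. Since $h\geq2$, we can fix an integer $C_0$ such that every prime $\ell>h^{C_0}$ has this property and also satisfies $\ell\geq11$ and $\ell>\log_2|\Delta|$.

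\begin{definition}
A prime $\ell$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] $\ell>h^{C_0}$ and $\ell\nmid\Delta$;
\item[(A2)] $E$ is ordinary at $\ell$;
\item[(A3)] $\ell\nmid p^2-1$ for every prime $p\mid\Delta$.
\end{itemize}
\end{definition}

In the rest of this section and the next, $\ell$ is admissible.

\begin{lemma}\label{lem:image}
The group $G$ contains $-1$ and acts irreducibly on $V$. Every quadratic subfield of $F$ has discriminant $O(\ell)$.
\end{lemma}

\begin{proof}
Without CM, we have $G=\mathrm{GL}(V)$, and the maximal abelian subfield of $F$ is $\Q(\mu_\ell)$.

Suppose that $E$ has CM by an order in $K$. There are thirteen possible orders, all of conductor at most $3$. By (A2), $\ell$ splits in $K$, so $V$ is a sum of two lines. These are preserved by $\mathrm{Gal}(\overline\Q/K)$ and exchanged by complex conjugation. Let $\chi$ be the mod-$\ell$ cyclotomic character. Inertia at one prime of $K$ above $\ell$ acts as $\mathrm{diag}(\chi,1)$, and at the other as $\mathrm{diag}(1,\chi)$. Hence $G$ is the full normaliser of the diagonal torus, which contains $-1$ and is irreducible. Its abelianisation has order $2(\ell-1)$, so the maximal abelian subfield of $F$ is $K(\mu_\ell)$.
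\end{proof}

In particular $E(\Q)[\ell]=0$. The Kummer sequences then give
\begin{equation}\label{eq:sel}
s_\ell=r+\dim\Sha[\ell],\qquad s_\ell\geq\operatorname{corank}\Sel_{\ell^\infty}(E/\Q).
\end{equation}

\subsection{Cohomology over $\Q$}
The Weil pairing $e$ identifies $V$ with $\Hom(V,\mu_\ell)$. For any field $k\supseteq F$, Kummer theory therefore gives
\[
\HH^1(k,V)=\Hom(V,k^\times/\ell).
\]
Here a cocycle $c$ corresponds to the map sending $T$ to the element whose Kummer character is $\sigma\mapsto e(c(\sigma),T)$.

\begin{lemma}\label{lem:global}
Restriction is an isomorphism $\HH^1(\Q,V)\to\Hom_G(V,F^\times/\ell)$.
\end{lemma}

\begin{proof}
The central element $-1\in G$ acts on $\HH^i(G,V)$ both trivially and as $-1$, so these groups vanish. Now apply the inflation-restriction sequence.
\end{proof}

\subsection{Cohomology at a bad prime}

\begin{lemma}\label{lem:bad}
If $p\mid N$, then $\HH^1(\Q_p,V)=0$.
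\end{lemma}

\begin{proof}
The group $E(\Q_p)$ has a filtration with three pieces: a pro-$p$ group, a group of order $p$ or $p\pm1$, and a group of order $c_p\leq\max(4,v_p(\Delta))$. By (A1) and (A3), none has $\ell$-torsion. So $\HH^0(\Q_p,V)=0$, and $\HH^2(\Q_p,V)=0$ by local duality. The local Euler characteristic formula gives the claim, since $p\neq\ell$.
\end{proof}

\subsection{Cohomology at $\ell$}
Fix a prime $w$ of $F$ above $\ell$, with decomposition group $G_w\subseteq G$.

\begin{lemma}\label{lem:atl}
The restriction $\HH^1(\Q_\ell,V)\to\HH^1(F_w,V)$ is injective.
\end{lemma}

\begin{proof}
The kernel is $\HH^1(G_w,V)$. By (A2) there is a $G_w$-stable line $V^+$ such that $G_w$ acts on $V/V^+$ by an unramified character $\lambda$, and on $V^+$ by $\chi\lambda^{-1}$. Let $P\subseteq G_w$ be the subgroup acting trivially on both. It is normal, of index prime to $\ell$, so $\HH^1(G_w,V)=\HH^1(P,V)^{G_w}$.

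We may assume that $P$ is generated by an element $\sigma$ of order $\ell$. The operator $\sum_{i<\ell}\sigma^i=(\sigma-1)^{\ell-1}$ vanishes on $V$, and $(\sigma-1)V=V^+$. Hence the natural map $\HH^1(P,V)\to\Hom(P,V/V^+)$ is an isomorphism. The group $G_w$ acts on $P$ by $\chi\lambda^{-2}$, so it acts on this line by $\chi^{-1}\lambda^3$. That character is non-trivial on inertia.
\end{proof}

Let $\kappa:E(\Q_\ell)\to\Hom(V,F_w^\times/\ell)$ be the Kummer map followed by restriction. It has a standard explicit form \cite[X.1]{Sil}. Put $t=-x/y$. For $T\in V\setminus\{O\}$, let $u_T\in F(E)$ have divisor $\ell(T)-\ell(O)$, normalised by $(t^\ell u_T)(O)=1$.

\begin{lemma}\label{lem:kummer}
If $P\in E(\Q_\ell)$ and $P\neq O,T$, then $\kappa(P)(T)$ is the class of $u_T(P)$.
\end{lemma}

\begin{proof}
Let $g_T\in F(E)$ have divisor $[\ell]^*((T)-(O))$, with $(tg_T)(O)=1/\ell$. Comparing divisors and leading terms gives $u_T\circ[\ell]=g_T^\ell$. If $\ell R=P$, then $g_T(R)^\ell=u_T(P)$. For $\sigma$ fixing $F_w$, the definition of the Weil pairing gives $\sigma(g_T(R))/g_T(R)=e(\sigma R-R,T)$.
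\end{proof}

\subsection{The Selmer group}
Define the $G$-module
\[
W:=\{\alpha\in F^\times/\ell\ :\ v_{\mathfrak p}(\alpha)\equiv0\bmod\ell\text{ for all primes }\mathfrak p\nmid\ell\}.
\]
For $\varphi:V\to W$, write $\varphi_w$ for its composite with $W\to F_w^\times/\ell$.

\begin{theorem}\label{thm:selmer}
We have
\[
\Sel_\ell(E/\Q)\simeq\{\varphi\in\Hom_G(V,W)\ :\ \varphi_w\in\kappa(E(\Q_\ell))\}.
\]
\end{theorem}

\begin{proof}
Let $c\in\HH^1(\Q,V)$ correspond to $\varphi$ under Lemma~\ref{lem:global}. There is no condition at the real place, as $\ell$ is odd.

At $p\nmid N\ell$, the Selmer condition says that $c$ is unramified. Since $F/\Q$ is unramified at $p$, this holds exactly when every $\varphi(T)$ has valuation divisible by $\ell$ at every prime above $p$.

At $p\mid N$, the class $c$ is locally trivial by Lemma~\ref{lem:bad}. So the Selmer condition and the valuation condition both hold automatically.

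The conditions away from $\ell$ thus amount to $\varphi(V)\subseteq W$. By Lemma~\ref{lem:atl}, the condition at $\ell$ can be tested over $F_w$.
\end{proof}

\section{Essential subroutines}\label{sec:sub}
From now on, a quantity is \emph{polynomial} if it is at most $(h\ell)^C$ for an absolute constant $C$.

\subsection{The division field and its $S$-units}
Lemma~\ref{lem:field} below constructs, in polynomial time, a monic polynomial $\Phi\in\Z[X]$ with $F=\Q[X]/(\Phi)$. The discriminant $d_F$ divides $\disc\Phi$, so $\log|d_F|$ is polynomial. Apart from integer factoring \cite{Sho}, our only quantum ingredient is the following.

\begin{theorem}[Biasse--Song]\label{thm:bs}
There is a quantum algorithm that, given a number field $F$, its ring of integers and a finite set $S$ of prime ideals, returns generators of the $S$-unit group $\OO_{F,S}^\times$, with error probability at most $1/10$. Its running time is polynomial in the input length, $[F:\Q]$, $\log|d_F|$, $\#S$ and $\max_{\mathfrak p\in S}\log\Nm\mathfrak p$.
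\end{theorem}

\begin{proof}
See \cite[Theorem 1.1]{BS}. No Riemann hypothesis is used there for this statement.
\end{proof}

The generators come in compact form, as products $\prod\gamma_i^{e_i}$ with explicit $\gamma_i\in F^\times$ and binary exponents $e_i$. Reducing the $e_i$ modulo $\ell$ gives elements of polynomial size with the same classes in $F^\times/\ell$.

\subsection{Test primes}
A \emph{test prime} is a prime $q\nmid\ell\disc\Phi$ modulo which $\Phi$ has a root. Such a prime splits completely in $F$, so $q\equiv1\bmod\ell$. For $\mathfrak q\mid q$ we have $F_{\mathfrak q}=\Q_q$, and
\begin{equation}\label{eq:symbol}
\alpha\longmapsto\Big(v_{\mathfrak q}(\alpha),\ \big(q^{-v_{\mathfrak q}(\alpha)}\alpha\big)^{(q-1)/\ell}\bmod\mathfrak q\Big)
\end{equation}
identifies $F_{\mathfrak q}^\times/\ell$ with $\F_\ell\times\mu_\ell(\F_q)\simeq\F_\ell^2$. For a finite set $Q$ of test primes, let $\mathrm{loc}_Q$ be the linear map on $F^\times/\ell$ that collects \eqref{eq:symbol} over all primes above $Q$.

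\begin{definition}
Let $\mathcal M$ be the set of cyclic extensions of $F$ of degree $\ell$ that are unramified outside $\ell$. A test prime $q$ \emph{detects} $M\in\mathcal M$ if some prime of $F$ above $q$ is inert in $M$. A finite set $Q$ of test primes is \emph{separating} if each $M\in\mathcal M$ is detected by a member of $Q$.
\end{definition}

Let $S$ be the set of primes of $F$ above $Q\cup\{\ell\}$. Let $U\subseteq F^\times/\ell$ consist of the classes whose valuations outside $S$ are divisible by $\ell$. Then $U$ is $G$-stable, and $W$ is the subspace of $U$ on which the valuations above $Q$ also vanish modulo $\ell$.

\begin{lemma}\label{lem:sep}
If $Q$ is separating, then $U=\OO_{F,S}^\times/\ell$, its dimension is $n/2+\#S$, and $\mathrm{loc}_Q$ is injective on $U$.
\end{lemma}

\begin{proof}
We have the exact sequence
\begin{equation}\label{eq:US}
0\longrightarrow\OO_{F,S}^\times/\ell\longrightarrow U\longrightarrow\mathrm{Cl}(\OO_{F,S})[\ell]\longrightarrow0.
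\end{equation}
If the last term were non-zero, class field theory would give an unramified $M\in\mathcal M$ in which all of $S$ splits. No member of $Q$ would detect it. The dimension follows from Dirichlet's theorem, since $F$ is totally complex and contains $\mu_\ell$.

If $\alpha\in U$ is non-trivial and $\mathrm{loc}_Q(\alpha)=0$, then $F(\alpha^{1/\ell})$ belongs to $\mathcal M$ and splits above $Q$. This is again impossible.
\end{proof}

\begin{lemma}\label{lem:cheb}
There is an absolute integer $C_1$ with the following property. If $\log_2x\geq(h\ell)^{C_1}$, then each $M\in\mathcal M$ is detected by at least $x/(4n\log x)$ test primes $q\leq x$. Under ERH, this holds as soon as $x\geq(h\ell)^{C_1}$.
\end{lemma}

\begin{proof}
The different of $M/F$ divides $\ell^2$. Hence $\log|d_M|\leq\ell\log|d_F|+2n\ell\log\ell$, which is polynomial. For $\sigma\in\mathrm{Gal}(M/F)$, let $\pi_\sigma(x)$ count the unramified primes of $F$ with norm at most $x$ and Frobenius $\sigma$. By Lagarias and Odlyzko \cite[Theorem 1.3]{LO}, for $\log x\geq10n\ell(\log|d_M|)^2$ we have
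\begin{equation}\label{eq:lo}
\Big|\pi_\sigma(x)-\frac{\Li(x)}\ell\Big|\leq\frac{\Li(x^\beta)}\ell+O\Big(x\exp\big(-c\sqrt{(\log x)/(n\ell)}\big)\Big),
\end{equation}
with $c>0$ absolute. The first term on the right occurs only if $\zeta_M$ has a real zero $\beta\geq1-1/(4\log|d_M|)$.

We bound $\beta$ using two results of Stark \cite[Lemma 3, Theorem 3]{Sta}. First, a zero in this range is simple. Second, if $k'/k$ is Galois, a simple real zero of $\zeta_{k'}$ is a zero of the zeta function of an intermediate field of degree at most two over $k$. Applied to $M/F$, which has odd degree, they give $\zeta_F(\beta)=0$. Applied to $F/\Q$, they show that $\beta$ is a zero for a quadratic subfield of $F$. That field has discriminant $O(\ell)$ by Lemma~\ref{lem:image}, so $1-\beta\gg1/\ell$ by \cite[Chapter 14]{Dav}.

For large $C_1$, the right side of \eqref{eq:lo} is therefore at most $\Li(x)/(2\ell)$. Under ERH the error is $O(\sqrt x\,(\log|d_M|+n\ell\log x))$ by \cite[Theorem 1.1]{LO}, and the same bound holds for $x\geq(h\ell)^{C_1}$.

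Summing over $\sigma\neq1$ gives at least $\frac5{11}\Li(x)$ inert primes of norm at most $x$. At most $n\sqrt x$ of them have degree greater than one, and at most $n\log_2|\ell\disc\Phi|$ divide $\ell\disc\Phi$. At least $x/(4\log x)$ remain. Each lies above a test prime, and no test prime is counted more than $n$ times.
\end{proof}

\begin{lemma}\label{lem:sample}
Put $x=2^{(h\ell)^{C_1}}$ and $b=3n+\log_2|d_F|$. Draw at least $4n(b\log\ell+3)\log x$ independent uniform integers from $[1,x]$. With probability at least $9/10$, the test primes among them form a separating set.
\end{lemma}

\begin{proof}
Every ideal class of $F$ contains an integral ideal of norm at most $|d_F|^{1/2}$. The number of such ideals is at most $|d_F|\zeta_F(2)\leq2^n|d_F|$. The sequence \eqref{eq:US} with $Q=\emptyset$ then gives $\dim W\leq b$. By Kummer theory, $\#\mathcal M\leq\ell^b$. By Lemma~\ref{lem:cheb}, a given $M$ goes undetected with probability at most $\ell^{-b}e^{-3}$. Take the union bound.
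\end{proof}

\subsection{The local Kummer image}
Let $\mathcal A\subset\Q$ consist of $\ell^{-2}$ and the integers $0\leq a<\ell$ for which $a^3+Aa+B$ is a non-zero square modulo $\ell$. For each $a\in\mathcal A$, choose a point $P_a\in E(\Q_\ell)$ with $x$-coordinate $a$. Such a point exists by Hensel's lemma.

\begin{lemma}\label{lem:points}
The points $P_a$ generate $E(\Q_\ell)/\ell$, and none of them lies in $V$.
\end{lemma}

\begin{proof}
The reductions of the $\pm P_a$ include every point of $E(\F_\ell)$ that is not $2$-torsion. So they generate $E(\F_\ell)/\ell$. The kernel of reduction is isomorphic to $\Z_\ell$, and $P_{\ell^{-2}}$ is a topological generator because $v_\ell(t(P_{\ell^{-2}}))=1$. Finally, a point of order $\ell$ with rational $x$-coordinate would span a $G$-stable line, contrary to Lemma~\ref{lem:image}.
\end{proof}

\subsection{Computing the Selmer rank}
Algorithm~\ref{alg:selmer} assembles these pieces.

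\begin{algorithm}[ht]
\caption{\texttt{Computing the $\ell$-Selmer rank}}\label{alg:selmer}
\begin{itemize}
\item \textbf{Input:} The curve $E$ and an admissible prime $\ell$.
\item \textbf{Output:} The integer $s_\ell$.
\end{itemize}
\begin{algorithmic}[1]
\STATE Construct $\Phi$, a basis $T_1,T_2$ of $V$, and the action of $G$ on $F$ and $V$.
\STATE Factor $\disc\Phi$. Compute $\OO_F$ and the primes above $\ell$, and select $w$.
\STATE Sample a set $Q$ of test primes as in Lemma~\ref{lem:sample}, and form $S$.
\STATE Compute generators of $\OO_{F,S}^\times$ by Theorem~\ref{thm:bs}, and reduce their exponents modulo $\ell$. Select among them a basis of $U$, using $\mathrm{loc}_Q$.
\STATE Using $\mathrm{loc}_Q$, compute the subspace $W$, the matrices of $G$ on it, and a basis of $\Hom_G(V,W)$.
\STATE Compute the map $W\to F_w^\times/\ell$. Compute the span $\mathcal K\subseteq\Hom(V,F_w^\times/\ell)$ of the maps $T_i\mapsto u_{T_i}(P_a)$, for $a\in\mathcal A$.
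\STATE Return the dimension of $\{\varphi\in\Hom_G(V,W):\varphi_w\in\mathcal K\}$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:algsel}
Algorithm~\ref{alg:selmer} returns $s_\ell$ with probability at least $2/3$.
\end{theorem}

\begin{proof}
Steps 2, 3 and 4 each fail with probability at most $1/10$. Suppose that they succeed. By Lemma~\ref{lem:sep}, the $S$-units span $U$ and $\mathrm{loc}_Q$ detects all linear relations among them. So Steps 4 and 5 are correct. By Lemmas~\ref{lem:kummer} and~\ref{lem:points}, $\mathcal K=\kappa(E(\Q_\ell))$. Theorem~\ref{thm:selmer} completes the proof.
\end{proof}

\subsection{Certifying the Selmer rank}

\begin{theorem}\label{thm:cert}
Under ERH, the value of $s_\ell$ has a certificate of polynomial length that can be checked in deterministic classical polynomial time.
\end{theorem}

\begin{proof}
The verifier takes for $Q$ the set of all test primes up to $(h\ell)^{C_1}$. It is separating by Lemma~\ref{lem:cheb}. The certificate consists of the prime factorisation of $\disc\Phi$ and of $n/2+\#S$ equations
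\[
\alpha_i\OO_F=\mathfrak b_i\mathfrak a_i^\ell,
\]
where $\alpha_i\in\OO_F$ is non-zero, $\mathfrak a_i$ is an integral ideal, and $\mathfrak b_i$ is a product of primes in $S$ with exponents less than $\ell$. The verifier checks the factorisation \cite{AKS}, the equations, and the independence of the vectors $\mathrm{loc}_Q(\alpha_i)$. By Lemma~\ref{lem:sep}, the $\alpha_i$ then form a basis of $U$. The remaining steps of Algorithm~\ref{alg:selmer} are deterministic and polynomial by Lemma~\ref{lem:selcomp}.

We must show that every class in $U$ has a short representative. Take any representative $\alpha$ and write $\alpha\OO_F=\mathfrak b\mathfrak a^\ell$, with $\mathfrak b$ as above and $\mathfrak a$ fractional. For each complex embedding $\sigma$, put
\[
B_\sigma:=|d_F|^{1/(2n)}(\Nm\mathfrak b)^{1/(n\ell)}|\sigma\alpha|^{-1/\ell}.
\]
Then $\prod_\sigma B_\sigma=|d_F|^{1/2}/\Nm\mathfrak a$. Minkowski's theorem gives a non-zero $\gamma\in\mathfrak a^{-1}$ with $|\sigma\gamma|\leq B_\sigma$ for all $\sigma$. The element $\alpha\gamma^\ell$ generates the integral ideal $\mathfrak b(\gamma\mathfrak a)^\ell$. Its conjugates are at most $|d_F|^{\ell/(2n)}(\Nm\mathfrak b)^{1/n}$ in absolute value, and $\Nm(\gamma\mathfrak a)\leq|d_F|^{1/2}$. Hence it and the ideal $\gamma\mathfrak a$ have polynomial size.
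\end{proof}

\section{The exceptional primes}\label{sec:exc}
Call an admissible prime $\ell$ \emph{exceptional} if $\Sha[\ell]\neq0$. By \eqref{eq:sel}, these are the primes with $s_\ell>r$. This section bounds their number and shows that small admissible primes are more plentiful.

\subsection{Known cases of the conjecture}
By Gross--Zagier and Kolyvagin \cite{GZ,Kol}, if $\ran\leq1$, then $r=\ran$, the group $\Sha$ is finite, and $\Theta(E)$ is rational. We also need the following results from Iwasawa theory.

\begin{theorem}\label{thm:iwasawa}
Let $\ell$ be admissible.
\begin{itemize}
\item[(i)] If $\Sel_{\ell^\infty}(E/\Q)$ has corank $k\in\{0,1\}$, then $\ran=k$.
\item[(ii)] If $\ran\leq1$, then $v_\ell(\Theta(E))=v_\ell(\#\Sha\cdot\prod_pc_p)$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that $E$ has no CM. The results of Burungale, Castella and Skinner \cite{BCS} require that $\ell>3$ be a good ordinary prime, that $V$ be irreducible, and, for (ii), that some $\sigma$ fixing $\mu_{\ell^\infty}$ satisfy $T_\ell E/(\sigma-1)T_\ell E\simeq\Z_\ell$. The last condition holds because $G=\mathrm{GL}(V)$ forces the $\ell$-adic image to contain $\mathrm{SL}_2(\Z_\ell)$ \cite[IV.3.4]{Ser}. The case $k=0$ of (i) follows from \cite[Theorem 1.1.2]{BCS} and the control theorem \cite[Theorem 4.1]{Gre}. The case $k=1$ is the consequence of \cite[Theorem 1.2.2]{BCS} recorded after that theorem. Part (ii) is \cite[Corollary 1.3.1]{BCS}.

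Suppose that $E$ has CM. Both statements are invariant under isogenies of degree prime to $\ell$, so we may assume that the order is maximal. For good ordinary $\ell>3$, the rank zero cases of (i) and (ii) are due to Rubin \cite{Rub}. The case $k=1$ of (i) is the main theorem of Burungale and Tian \cite{BT}. The rank one case of (ii) is due to Perrin-Riou and Rubin \cite{PR,Rub}; see also \cite[Corollary 1.4]{Kob}.
\end{proof}

\begin{remark}
The full formula \eqref{eq:bsd} has recently been announced whenever the Selmer corank at some prime is at most one \cite{OAIb}. It would shorten this section, but we do not use it.
\end{remark}

\subsection{A small Heegner discriminant}
Let $f=\sum a_kq^k$ be the newform of $E$, and write $E^D$ for the quadratic twist of $E$ by $D$.

\begin{lemma}\label{lem:heegner}
Suppose that $\ran$ is odd. There is a fundamental discriminant $D<0$ such that $D$ is prime to $2N$, is a square modulo $4N$, and satisfies $|D|\leq8N^3$ and $L(E^D,1)\neq0$.
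\end{lemma}

\begin{proof}
By Skoruppa and Zagier \cite{SZ}, there is a non-zero Jacobi cusp form of weight $2$ and index $N$ with the Hecke eigenvalues of $f$. Its coefficients $c(D,b)$ are indexed by $D<0$ and $b\bmod2N$ with $b^2\equiv D\bmod4N$. For fundamental $D$ prime to $N$, the number $|c(D,b)|^2$ is a positive multiple of $L(E^D,1)$ \cite[II.4, Corollary 1]{GKZ}.

By \cite{BFH}, there is a fundamental $D_0<0$ such that every prime dividing $2N$ splits in $\Q(\sqrt{D_0})$ and $L(E^{D_0},1)\neq0$. Choose $b_0$ with $b_0^2\equiv D_0\bmod4N$. It is prime to $2N$. The series
\[
\sum_{D\equiv b_0^2\ (4N)}c(D,b_0)\,q^{|D|/(4N)}
\]
is then a non-zero holomorphic form of weight $3/2$ on $\Gamma(4N)$, with a multiplier system \cite[\S5]{EZ}. By the valence formula, it has a non-zero coefficient $c(D',b_0)$ with $|D'|\leq\frac32\cdot\frac{(4N)^3}{12}=8N^3$.

The integer $D'$ is prime to $2N$. Write $D'=Dk^2$ with $D$ fundamental, and choose $b$ with $kb\equiv b_0\bmod2N$. For primes $p\nmid2N$, the Hecke relation \cite[\S4]{EZ} reads
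\[
c(p^2d,pb')=\Big(a_p-\Big(\frac dp\Big)\Big)c(d,b')-p\,c(d/p^2,b'/p),
\]
where the last term is absent if $p^2\nmid d$. By induction on $k$, the coefficient $c(D',b_0)$ is a multiple of $c(D,b)$. So $c(D,b)\neq0$, and $L(E^D,1)\neq0$.
\end{proof}

\subsection{Height of the leading coefficient}

\begin{theorem}\label{thm:height}
If $\ran\leq1$, the numerator and denominator of $\Theta(E)$ are at most $2^{O(h)}$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:arch} gives $|\Theta(E)|\leq2^{O(h)}$, so it suffices to bound the denominator. Let $\Lambda$ be the N\'eron lattice of $E$. By Lemma~\ref{lem:manin}, there is a parametrisation $X_0(N)\to E$ with Manin constant $m\leq N$.

\smallskip\noindent\textbf{Rank zero.} Let $p$ be a prime factor of $N+1$. The Hecke relation for modular symbols \cite[\S2.8]{Cre} shows that $(p+1-a_p)L(E,1)$ is the integral of $2\pi if(\tau)\,d\tau$ over a closed cycle on $X_0(N)$. Hence
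\[
m(p+1-a_p)L(E,1)\in\Lambda\cap\mathbb R\subseteq\tfrac12\Omega\,\Z.
\]
The denominator of $\Theta(E)$ therefore divides $2m(p+1-a_p)$, a positive integer of size $O(N^2)$.

\smallskip\noindent\textbf{Rank one.} Write $\doteq$ for equality up to a non-zero rational factor whose numerator and denominator are at most $2^{O(h)}$. Take $D$ from Lemma~\ref{lem:heegner}. The equation $y^2=x^3+AD^2x+BD^3$ of $E^D$ has size $O(h)$. By the rank zero case, $L(E^D,1)\doteq\Omega(E^D)$.

Let $i\Omega^-$ generate $\Lambda\cap i\mathbb R$, with $\Omega^->0$. Then $\mathrm{covol}(\Lambda)\doteq\Omega\Omega^-$. The period lattices of our equations for $E$ and $E^D$ differ by the factor $\sqrt D$. Passing to a minimal model scales a lattice by an integer whose twelfth power divides the discriminant. Hence $\Omega(E^D)\doteq\Omega^-/\sqrt{|D|}$.

Let $Y\in E(\Q(\sqrt D))$ be the Heegner point for our parametrisation. The Gross--Zagier formula \cite[V.2.1]{GZ} gives
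\[
L'(E,1)\,L(E^D,1)\doteq\frac{\mathrm{covol}(\Lambda)\,\hat h(Y)}{m^2\sqrt{|D|}},
\]
so $L'(E,1)\doteq\Omega\,\hat h(Y)$. Since $E^D(\Q)$ is finite, $2Y$ differs from $Y+\overline Y\in E(\Q)$ by a torsion point. Thus $\hat h(Y)\doteq k^2\Reg$ for a non-zero integer $k$. We obtain $\Theta(E)\doteq k^2$, which bounds the denominator.
\end{proof}

\subsection{Counting primes}

\begin{theorem}\label{thm:few}
There is an absolute integer $C_2$ such that $E$ has fewer than $C_2h^2$ exceptional primes, provided that $\ran\leq1$ or that BSD holds for $E$.
\end{theorem}

\begin{proof}
If $\ran\leq1$, every exceptional prime divides the numerator of $\Theta(E)$, by Theorem~\ref{thm:iwasawa}(ii). Theorem~\ref{thm:height} leaves $O(h)$ of them.

If BSD holds, then $\#\Sha\leq256\,\Theta(E)$ by \eqref{eq:bsd} and Mazur's bound on torsion. Since $r=\ran$, Lemma~\ref{lem:arch} gives $r=O(h)$ and $\Theta(E)\leq2^{O(h^2)}$.
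\end{proof}

Bounds of this kind under BSD go back to Manin \cite{Man} and Goldfeld--Szpiro \cite{GS}.

\begin{lemma}\label{lem:many}
There is an absolute constant $C_3$ such that $E$ has at least $C_2h^2$ admissible primes below $h^{C_3}$.
\end{lemma}

\begin{proof}
Conditions (A1) and (A3) exclude at most $h^{C_0}+O(h)$ primes. If $E$ has CM, every good prime that splits in the CM field is ordinary. There are finitely many such fields, so $\gg x/\log x$ primes up to $x$ split once $x$ exceeds an absolute constant. If $E$ has no CM, Lemma~\ref{lem:ss} shows that (A2) excludes $O(x^{3/4}(h+\log x))$ primes up to $x$. In both cases, take $x=h^{C_3}$ with $C_3$ large.
\end{proof}

\section{Main theorem}\label{sec:main}
Let $\mathcal L$ be the set of the $C_2h^2$ smallest admissible primes, and define
\[
\rho(E):=\min_{\ell\in\mathcal L}s_\ell.
\]

\begin{theorem}\label{thm:main}
Let $E/\Q$ be an elliptic curve.
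\begin{itemize}
\item[(i)] Algorithm~\ref{alg:main} computes $\rho(E)$ with probability at least $2/3$, in quantum time polynomial in $h$.
\item[(ii)] We have $\rho(E)\geq r$. If $\ran\leq1$, then $\rho(E)=r=\ran$. If $\ran\geq2$, then $\rho(E)\geq2$.
\item[(iii)] If $\Sha$ is finite, then $\min(\rho(E),2)=\min(r,2)$.
\item[(iv)] If BSD holds for $E$, then $\rho(E)=r$.
\item[(v)] Under ERH, the value of $\rho(E)$ has a certificate that can be checked in deterministic classical time polynomial in $h$.
\end{itemize}
\end{theorem}

\begin{algorithm}[ht]
\caption{\texttt{Computing the rank}}\label{alg:main}
\begin{itemize}
\item \textbf{Input:} The coefficients $A,B$ of $E$.
\item \textbf{Output:} The integer $\rho(E)$.
\end{itemize}
\begin{algorithmic}[1]
\STATE Factor $\Delta$, with error probability at most $1/6$.
\STATE Test (A1)--(A3) on successive primes until $\mathcal L$ has been found.
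\STATE For each $\ell\in\mathcal L$, repeat Algorithm~\ref{alg:selmer} and take the majority answer, so that the error probability is at most $1/(6\#\mathcal L)$.
\STATE Return the least of these answers.
\end{algorithmic}
\end{algorithm}

\begin{proof}
(i) Correctness follows from Theorem~\ref{thm:algsel}, and the running time from Lemma~\ref{lem:maincomp}.

(ii) The inequality $\rho(E)\geq r$ follows from \eqref{eq:sel}. If $\ran\leq1$, then $r=\ran$, and by Theorem~\ref{thm:few} some $\ell\in\mathcal L$ is not exceptional. For that prime $s_\ell=r$. If $\ran\geq2$, Theorem~\ref{thm:iwasawa}(i) shows that $\Sel_{\ell^\infty}(E/\Q)$ has corank at least two for every $\ell\in\mathcal L$. By \eqref{eq:sel}, every $s_\ell$ is at least two.

(iii) Now each corank equals $r$. If $r\leq1$, then $\ran=r$ by Theorem~\ref{thm:iwasawa}(i), and (ii) gives $\rho(E)=r$. If $r\geq2$, then $\rho(E)\geq r\geq2$.

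(iv) By Theorem~\ref{thm:few}, some $\ell\in\mathcal L$ is not exceptional.

(v) The certificate contains the prime factorisation of $\Delta$, from which the verifier finds $\mathcal L$. It also contains the certificate of Theorem~\ref{thm:cert} for each $\ell\in\mathcal L$. These primes are at most $h^{C_3}$ by Lemma~\ref{lem:many}.
\end{proof}

Theorem~\ref{thm:intro} is contained in (i), (ii) and (iv). By (ii), $L(E,1)=0$ exactly when $\rho(E)>0$. By (iii), if $\Sha$ is finite, this is also the condition for $E(\Q)$ to be infinite. Corollary~\ref{cor:intro} now follows from (i) and (v).

\section{Complexity analyses}\label{sec:comp}
We prove polynomial bounds only, and make no attempt to optimise exponents. Any run that exceeds its time bound is stopped and counted as a failure.

\subsection{Algorithm of Section~\ref{sec:sub}}

\begin{lemma}\label{lem:field}
Step 1 of Algorithm~\ref{alg:selmer} takes deterministic polynomial time.
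\end{lemma}

\begin{proof}
The $\ell$-division polynomial has degree $(\ell^2-1)/2$ and coefficients of polynomial length. Adjoin one of its roots and a corresponding $y$-coordinate, obtaining $T_1$. Then adjoin a root that does not come from a multiple of $T_1$, and a corresponding $y$-coordinate, obtaining $T_2$. Each of the four steps needs a factorisation over a number field and a primitive element, and both take polynomial time \cite{Lan,Len}. Factoring $\Phi$ over $F$ gives the automorphisms. Their matrices on $V$ are found by listing its $\ell^2$ points.
\end{proof}

\begin{lemma}\label{lem:selcomp}
Algorithm~\ref{alg:selmer} runs in quantum polynomial time. Suppose that the factorisation of $\disc\Phi$ and a basis of $U$ of polynomial size are supplied, and that $Q$ consists of all test primes up to a polynomial bound. Then what remains is deterministic, classical and polynomial.
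\end{lemma}

\begin{proof}
\hfill
\begin{itemize}
\item Step 2: Use Shor's algorithm \cite{Sho}. Given the factorisation, $\OO_F$ and the primes above $\ell$ are found in deterministic polynomial time \cite[\S4]{Len}.

\item Step 3: Both $\log x$ and the number of samples are polynomial. Primality is tested by \cite{AKS}. The primes above a test prime $q$ correspond to the roots of $\Phi$ modulo $q$. These are found by randomised factoring, or by exhaustive search when $q$ is itself polynomial.

\item Step 4: The parameters in Theorem~\ref{thm:bs} are polynomial. An element $\alpha$ of polynomial size has polynomial valuations. So \eqref{eq:symbol} can be evaluated after lifting a root of $\Phi$ to polynomial $q$-adic precision. Logarithms in $\mu_\ell(\F_q)$ are read from a table of $\ell$ entries.

\item Step 5: For $\sigma\in G$ and a basis element $\alpha$ of $U$, express $\mathrm{loc}_Q(\sigma\alpha)$ in terms of the images of the basis. Equivariance is then a linear system over $\F_\ell$ of polynomial size.

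\item Step 6, coordinates at $w$: Since $\ell\geq3$, every element of $1+\ell^2\OO_{F_w}$ is an $\ell$-th power. Fix a uniformiser $\varpi$ and put
\[
J:=(1+w\OO_{F_w})/(1+\ell^2\OO_{F_w}).
\]
The map $\alpha\mapsto(v_w(\alpha),(\alpha\varpi^{-v_w(\alpha)})^{\Nm w-1})$ identifies $F_w^\times/\ell$ with $\F_\ell\times J/\ell$. The group $J$ has a filtration of polynomial length whose quotients are copies of the additive group $\OO_F/w$. A presentation of $J$, and coordinates in it, are therefore found by linear algebra \cite[\S4.2]{Coh}.

\item Step 6, Kummer images: The function $u_T$ has the form $g_1(x)+g_2(x)y$ with $g_1,g_2\in F[x]$ of degree less than $\ell$. It is found by a linear system expressing vanishing to order $\ell$ at $T$. The value $u_T(P_a)$ is algebraic, of polynomial degree and logarithmic height, and is non-zero by Lemma~\ref{lem:points}. Its valuation is thus polynomial. Replacing $y(P_a)$ by a rational approximation of polynomial $\ell$-adic precision changes this value only by a factor in $1+\ell^2\OO_{F_w}$.

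\item Step 7: This is linear algebra over $\F_\ell$.\qedhere
\end{itemize}
\end{proof}

\subsection{Algorithm of Section~\ref{sec:main}}

\begin{lemma}\label{lem:maincomp}
Algorithm~\ref{alg:main} runs in quantum time polynomial in $h$.
\end{lemma}

\begin{proof}
\hfill
\begin{itemize}
\item Step 1: The integer $\Delta$ has $O(h)$ digits.
\item Step 2: By Lemma~\ref{lem:many}, only primes below $h^{C_3}$ are examined. Condition (A2) is tested by listing the points of $E(\F_\ell)$.
\item Steps 3 and 4: There are $O(h^2\log h)$ calls to Algorithm~\ref{alg:selmer}, each with $\ell\leq h^{C_3}$. Apply Lemma~\ref{lem:selcomp}.\qedhere
\end{itemize}
\end{proof}

\section{Conclusion}
We have shown that descents at polynomially many small primes decide the vanishing of $L(E,1)$, that under BSD they determine the rank, and that a quantum computer can carry them out in polynomial time. The exponent is large, and the algorithm produces no rational points. Three problems remain open: to compute the order of $\Sha$ in the same time, to treat abelian varieties of fixed dimension, and to find a classical algorithm that is subexponential in $h$.

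\begin{thebibliography}{BCDT01}
\small
\bibitem[AKS04]{AKS} M. Agrawal, N. Kayal and N. Saxena. PRIMES is in P. \emph{Ann. of Math.} 160 (2004), 781--793.
\bibitem[BS16]{BS} J.-F. Biasse and F. Song. Efficient quantum algorithms for computing class groups and solving the principal ideal problem in arbitrary degree number fields. \emph{SODA 2016}, 893--902. Detailed version: arXiv:2510.02280.
\bibitem[BCDT01]{BCDT} C. Breuil, B. Conrad, F. Diamond and R. Taylor. On the modularity of elliptic curves over $\Q$: wild 3-adic exercises. \emph{J. Amer. Math. Soc.} 14 (2001), 843--939.
\bibitem[BFH90]{BFH} D. Bump, S. Friedberg and J. Hoffstein. Nonvanishing theorems for $L$-functions of modular forms and their derivatives. \emph{Invent. Math.} 102 (1990), 543--618.
\bibitem[BCS25]{BCS} A. Burungale, F. Castella and C. Skinner. Base change and Iwasawa main conjectures for $\mathrm{GL}_2$. \emph{Int. Math. Res. Not.} (2025). arXiv:2405.00270.
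\bibitem[BT20]{BT} A. Burungale and Y. Tian. $p$-converse to a theorem of Gross--Zagier, Kolyvagin and Rubin. \emph{Invent. Math.} 220 (2020), 211--253.
\bibitem[CDT25]{CDT} F. Calegari, V. Dimitrov and Y. Tang. The unbounded denominators conjecture. \emph{J. Amer. Math. Soc.} 38 (2025), 627--702.
\bibitem[CLN26]{CLN} Z. Chi, S. Liu and P. Nie. On the Manin constant. arXiv:2610.25672, 2026.
\bibitem[Coh00]{Coh} H. Cohen. \emph{Advanced Topics in Computational Number Theory}. Springer, 2000.
\bibitem[CE11]{CE} J.-M. Couveignes and B. Edixhoven (eds.). \emph{Computational Aspects of Modular Forms and Galois Representations}. Princeton University Press, 2011.
\bibitem[Cre97]{Cre} J. Cremona. \emph{Algorithms for Modular Elliptic Curves}, 2nd ed. Cambridge University Press, 1997.
\bibitem[Dav00]{Dav} H. Davenport. \emph{Multiplicative Number Theory}, 3rd ed. Springer, 2000.
\bibitem[DSS00]{DSS} Z. Djabri, E. Schaefer and N. Smart. Computing the $p$-Selmer group of an elliptic curve. \emph{Trans. Amer. Math. Soc.} 352 (2000), 5583--5597.
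\bibitem[EZ85]{EZ} M. Eichler and D. Zagier. \emph{The Theory of Jacobi Forms}. Birkh\"auser, 1985.
\bibitem[EHKS14]{EHKS} K. Eisentr\"ager, S. Hallgren, A. Kitaev and F. Song. A quantum algorithm for computing the unit group of an arbitrary degree number field. \emph{STOC 2014}, 293--302.
\bibitem[Elk91]{Elk} N. Elkies. Distribution of supersingular primes. \emph{Ast\'erisque} 198--200 (1991), 127--132.
\bibitem[\'Eti25]{Eti} F. \'Etienne. An algorithm to compute Selmer groups via resolutions by permutation modules. Preprint, 2025.
\bibitem[GS95]{GS} D. Goldfeld and L. Szpiro. Bounds for the order of the Tate--Shafarevich group. \emph{Compositio Math.} 97 (1995), 71--87.
\bibitem[Gre99]{Gre} R. Greenberg. Iwasawa theory for elliptic curves. \emph{Lecture Notes in Math.} 1716 (1999), 51--144.
\bibitem[Gro91]{Gro} B. Gross. Kolyvagin's work on modular elliptic curves. In \emph{$L$-functions and Arithmetic}, Cambridge University Press, 1991, 235--256.
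\bibitem[GKZ87]{GKZ} B. Gross, W. Kohnen and D. Zagier. Heegner points and derivatives of $L$-series II. \emph{Math. Ann.} 278 (1987), 497--562.
\bibitem[GZ86]{GZ} B. Gross and D. Zagier. Heegner points and derivatives of $L$-series. \emph{Invent. Math.} 84 (1986), 225--320.
\bibitem[Hal05]{Hal} S. Hallgren. Fast quantum algorithms for computing the unit group and class group of a number field. \emph{STOC 2005}, 468--474.
\bibitem[Hon70]{Hon} T. Honda. On the theory of commutative formal groups. \emph{J. Math. Soc. Japan} 22 (1970), 213--246.
\bibitem[Kan89]{Kan} M. Kaneko. Supersingular $j$-invariants as singular moduli mod $p$. \emph{Osaka J. Math.} 26 (1989), 849--855.
\bibitem[Ked06]{Ked} K. Kedlaya. Quantum computation of zeta functions of curves. \emph{Comput. Complexity} 15 (2006), 1--19.
\bibitem[Kob13]{Kob} S. Kobayashi. The $p$-adic Gross--Zagier formula for elliptic curves at supersingular primes. \emph{Invent. Math.} 191 (2013), 527--629.
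\bibitem[Kol90]{Kol} V. Kolyvagin. Euler systems. In \emph{The Grothendieck Festschrift II}, Birkh\"auser, 1990, 435--483.
\bibitem[LO77]{LO} J. Lagarias and A. Odlyzko. Effective versions of the Chebotarev density theorem. In \emph{Algebraic Number Fields}, Academic Press, 1977, 409--464.
\bibitem[Lan85]{Lan} S. Landau. Factoring polynomials over algebraic number fields. \emph{SIAM J. Comput.} 14 (1985), 184--195.
\bibitem[Len92]{Len} H. W. Lenstra, Jr. Algorithms in algebraic number theory. \emph{Bull. Amer. Math. Soc.} 26 (1992), 211--244.
\bibitem[Man71]{Man} Yu. Manin. Cyclotomic fields and modular curves. \emph{Russian Math. Surveys} 26 (1971), no. 6, 7--78.
\bibitem[MW93]{MW} D. Masser and G. W\"ustholz. Galois properties of division fields of elliptic curves. \emph{Bull. London Math. Soc.} 25 (1993), 247--254.
\bibitem[Ope26a]{OAIa} OpenAI. The extended Riemann hypothesis for Dedekind zeta functions. Preprint, December 2026.
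\bibitem[Ope26b]{OAIb} OpenAI. Exact Birch--Swinnerton-Dyer formula from low Selmer corank. Preprint, October 2026.
\bibitem[PR87]{PR} B. Perrin-Riou. Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques. \emph{Invent. Math.} 89 (1987), 455--510.
\bibitem[Rub91]{Rub} K. Rubin. The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields. \emph{Invent. Math.} 103 (1991), 25--68.
\bibitem[SV25]{SV} N. Saxena and M. Venkatesh. Counting points on surfaces in polynomial time. arXiv preprint, 2025.
\bibitem[SS04]{SS} E. Schaefer and M. Stoll. How to do a $p$-descent on an elliptic curve. \emph{Trans. Amer. Math. Soc.} 356 (2004), 1209--1231.
\bibitem[Sch85]{Sch} R. Schoof. Elliptic curves over finite fields and the computation of square roots mod $p$. \emph{Math. Comp.} 44 (1985), 483--494.
\bibitem[Ser68]{Ser} J.-P. Serre. \emph{Abelian $\ell$-adic Representations and Elliptic Curves}. Benjamin, 1968.
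\bibitem[Sho97]{Sho} P. Shor. Polynomial-time algorithms for prime factorization and discrete logarithms on a quantum computer. \emph{SIAM J. Comput.} 26 (1997), 1484--1509.
\bibitem[Sil90]{Sil90} J. Silverman. The difference between the Weil height and the canonical height on elliptic curves. \emph{Math. Comp.} 55 (1990), 723--743.
\bibitem[Sil09]{Sil} J. Silverman. \emph{The Arithmetic of Elliptic Curves}, 2nd ed. Springer, 2009.
\bibitem[SZ88]{SZ} N.-P. Skoruppa and D. Zagier. Jacobi forms and a certain space of modular forms. \emph{Invent. Math.} 94 (1988), 113--146.
\bibitem[Sta74]{Sta} H. Stark. Some effective cases of the Brauer--Siegel theorem. \emph{Invent. Math.} 23 (1974), 135--152.
\bibitem[Thi94]{Thi} C. Thiel. Under the assumption of the generalized Riemann hypothesis verifying the class number belongs to $\mathsf{NP}\cap\mathsf{coNP}$. \emph{Lecture Notes in Comput. Sci.} 877 (1994), 234--247.
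\bibitem[Tun83]{Tun} J. Tunnell. A classical Diophantine problem and modular forms of weight $3/2$. \emph{Invent. Math.} 72 (1983), 323--334.
\bibitem[Woh64]{Woh} K. Wohlfahrt. An extension of F. Klein's level concept. \emph{Illinois J. Math.} 8 (1964), 529--535.
\end{thebibliography}

\appendix

\section{Supersingular primes}
The following bound is due to Elkies and Murty \cite{Elk}. We repeat their argument in order to track the dependence on $E$.

\begin{lemma}\label{lem:ss}
If $E$ has no CM, the number of supersingular primes $\ell\leq x$ with $\ell\nmid\Delta$ is $O(x^{3/4}(h+\log x))$.
\end{lemma}

\begin{proof}
Write $j(E)=u/v$ in lowest terms, so that $|u|,|v|\leq2^{O(h)}$, and put $Y=4\sqrt{x/3}$. Let $H_d$ be the class polynomial of the discriminant $d<0$. Kaneko \cite[Theorem 1]{Kan} proved that every supersingular $j$-invariant in $\F_\ell$ is a root of some $H_d$ with $|d|\leq4\sqrt{\ell/3}$. So each prime to be counted divides the integer
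\[
R:=\prod_{|d|\leq Y}v^{\deg H_d}H_d(u/v),
\]
which is non-zero because $E$ has no CM.

The integer $R$ is a product of factors $u-vj(\tau)$, one for each reduced primitive form $(a,b,c)$ of discriminant at least $-Y$. Such a form has $|b|\leq a\leq c$ and $3ac\leq Y$. Hence $a\leq\sqrt Y$, and each $a$ occurs in $O(Y)$ forms. Since $\operatorname{Im}\tau\leq\sqrt Y/(2a)$, the corresponding factor is at most $\exp(O(h+\sqrt Y/a))$ in absolute value. Summing over $a$ gives $\log|R|=O(Y^{3/2}(h+\log Y))$.
\end{proof}

\section{Height bounds}

\begin{lemma}\label{lem:arch}
The following hold.
\begin{itemize}
\item[(i)] $\ran=O(h)$ and $|L^{(\ran)}(E,1)|/\ran!\leq2^{O(h)}$.
\item[(ii)] $1/\Omega\leq2^{O(h)}$.
\item[(iii)] If $r\geq1$, then $1/\Reg\leq(r\cdot2^{O(h)})^r$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The functional equation and the Phragm\'en--Lindel\"of principle give $L(E,s)=O(N)$ on the disc $|s-2|\leq2$. The Euler product gives $|L(E,2)|\geq\zeta(3/2)^{-2}$. Jensen's formula now bounds $\ran$, and Cauchy's estimate on $|s-1|=1$ bounds the Taylor coefficient.

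(ii) The N\'eron differential is a non-zero integer multiple of $dx/(2y)$. For $x\geq2^{h+1}$ we have $0<x^3+Ax+B<2x^3$. So $\Omega\geq\int_{2^{h+1}}^\infty(2x^3)^{-1/2}\,dx=2^{-h/2}$.

(iii) Suitably normalised, the canonical height $\hat h(P)$ and the logarithmic height of $x(P)$ differ by $O(h)$ \cite{Sil90}. So the number $Z$ of rational points with $\hat h\leq1$ is at most $2^{O(h)}$. If a non-torsion point $P$ had $\hat h(P)\leq Z^{-2}$, then $O,P,\dots,ZP$ would be $Z+1$ such points. Thus the minimum of $\hat h$ on the Mordell--Weil lattice exceeds $Z^{-2}$. By Minkowski's theorem, this minimum is at most $r\cdot\Reg^{1/r}$.
\end{proof}

\section{The Manin constant}
Theorem~\ref{thm:height} needs a parametrisation of $E$ whose Manin constant is not too large. Chi, Liu and Nie \cite{CLN}, adapting an argument of Yin, have recently used the unbounded denominators theorem to prove the conjectures of Manin and Stevens, which give much more. As their work is a preprint, we derive the weak form that we need from the same theorem. We claim no novelty for it.

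\begin{lemma}\label{lem:manin}
Let $\omega$ be the N\'eron differential of $E$, and put $m:=[\Gamma_0(N):\Gamma_1(N)]\leq N$. There is a morphism $\pi:X_0(N)\to E$ over $\Q$ with $\pi(\infty)=O$ and $\pi^*\omega=m\cdot2\pi if(\tau)\,d\tau$.
\end{lemma}

\begin{proof}
Put $z(\tau):=\sum a_kq^k/k$. The periods $\lambda(\gamma):=z(\gamma\tau)-z(\tau)$ define a homomorphism on $\Gamma_0(N)$. By modularity there is a parametrisation $\pi_0$ over $\Q$, of the form $\tau\mapsto cz(\tau)\bmod\Lambda$, with $c$ a positive integer. So $\Gamma:=\lambda^{-1}(\Lambda)$ has finite index in $\Gamma_0(N)$.

Let $X(\tau)$ be the $x$-coordinate of the point $z(\tau)\bmod\Lambda$ on a global minimal model. It is a meromorphic modular function for $\Gamma$. By Honda \cite[Theorem 9]{Hon}, the formal group of this model is strictly isomorphic over $\Z$ to the formal group with logarithm $\sum a_kT^k/k$. The formal parameter of our point therefore lies in $q+q^2\Z[[q]]$, and $X\in\Z((q))$.

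The function $x\circ\pi_0$ is a non-constant rational function of $X$ over $\Q$, so $X$ is algebraic over $\Q(j)$. Choose a non-zero $R\in\Z[j]$ such that $RX$ is integral over $\Q[j]$. For large $k$, the function $\eta^{24k}RX$ is a holomorphic modular form for $\Gamma$ with coefficients in $\Z$. Calegari, Dimitrov and Tang \cite[Theorem 1]{CDT} proved that such a form is modular for a congruence subgroup. Hence $X$ is invariant under some $\Gamma(N')$ with $N\mid N'$. For $\gamma\in\Gamma(N')$, translation by $\lambda(\gamma)$ then preserves the $x$-coordinate on an open subset of $\mathbb C$, so $\lambda(\gamma)\in\Lambda$. Thus $\Gamma$ is a congruence subgroup.

Since $f$ is a cusp form, $\Gamma$ contains $-1$ and all parabolic elements of $\Gamma_0(N)$. In particular its cusp widths divide $N$, and Wohlfahrt's theorem \cite{Woh} gives $\Gamma\supseteq\Gamma(N)$. It also contains $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, so $\Gamma\supseteq\Gamma_1(N)$. Therefore $m\lambda$ takes values in $\Lambda$, and $\tau\mapsto mz(\tau)$ defines $\pi$. The two conditions in the statement determine $\pi$ and are Galois-invariant, so $\pi$ is defined over $\Q$.
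\end{proof}

\end{document}
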